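\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\begin{abstract}
For an odd prime $p$, we determine which sequences of integers occur as the exponents of $p$ in the class numbers of the layers of a $\Z_p$-extension of a number field. In particular, every non-decreasing sequence of non-negative integers which eventually satisfies Iwasawa's formula occurs. It follows that every triple $(\lambda,\mu,\nu)$, apart from those with $\lambda=\mu=0$ and $\nu<0$, is a triple of Iwasawa invariants. This extends results of Ozaki \cite{Oz04} and Fujii--Ohgi--Ozaki \cite{FOO}. We also prescribe the class groups of any finite number of layers as Galois modules, independently of $\lambda$ and $\mu$.
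\end{abstract}

\title[A Converse to Iwasawa's Class Number Formula]{A Converse to Iwasawa's Class Number Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Fix an odd prime $p$. Let $K_\infty/K$ be a $\Z_p$-extension of a number field, with layers $K_n$. Choose a topological generator $\gamma$ of $\Gamma=\Gal(K_\infty/K)$, and put $\Lambda=\Z_p[[\Gamma]]$ and $\omega_n=\gamma^{p^n}-1$. We write $A_n$ for the Sylow $p$-subgroup of the class group of $K_n$ and $p^{e_n}$ for its order, and we call $(e_n)_{n\geq0}$ the \emph{class number sequence} of $K_\infty/K$. The norm maps define the unramified Iwasawa module
$$X:=\varprojlim_n A_n .$$
By studying this module, Iwasawa \cite{Iw59} proved the following.

\begin{theorem}\label{iwasawa}\textbf{(Iwasawa)}
There are integers $\lambda\geq0$, $\mu\geq 0$ and $\nu$ such that
$$e_n=\mu p^n+\lambda n+\nu\qquad\text{for all }n\gg0 .$$
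\end{theorem}

This theorem leaves two things open. It does not say which invariants occur, and it gives no information on the layers below the point where the formula starts to hold.\\

The first question has been approached one invariant at a time. Iwasawa \cite{Iw73} constructed $\Z_p$-extensions with arbitrarily large $\mu$, and Hubbard--Washington \cite{HW} computed the invariants of many such examples for $p=2,3$. Ozaki \cite{Oz04} showed that every value of $\mu$ occurs with $\lambda=0$, and that every finite $\Lambda$-module occurs as $X$. Fujii--Ohgi--Ozaki \cite{FOO} showed that every value of $\lambda$ occurs with $\mu=0$ when $p=2,3,5$. Kataoka \cite{Ka} recently determined the possible pairs $(\lambda,\mu)$ for coverings of graphs, and he records the problem for number fields as open. Concerning the second question, the early layers can impose restrictions. Fukuda \cite{Fu} proved that if all the ramified primes are totally ramified and $e_{n+1}=e_n$ for one $n$, then the sequence is constant from that point on.\\

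Our main result (Theorem \ref{main}) describes the class number sequences completely.

\begin{theorem}\label{intro-main}
A sequence $(e_n)_{n\geq0}$ of non-negative integers is the class number sequence of a $\Z_p$-extension of a number field if and only if the following two conditions hold.
\begin{enumerate}
\item[(a)] There are integers $\lambda,\mu\geq0$ and $\nu$ with $e_n=\mu p^n+\lambda n+\nu$ for all $n\gg0$.
\item[(b)] There are an integer $u\geq0$ and a finite $\Lambda$-module $C$ such that
$$e_n=u-n+\log_p|C/\omega_nC|\quad(0\leq n\leq u),\qquad e_u\leq e_{u+1}\leq e_{u+2}\leq\cdots.$$
\end{enumerate}
The sequences coming from $\Z_p$-extensions with at least one totally ramified prime are exactly the non-decreasing sequences satisfying {\rm (a)}.
\end{theorem}

The integer $u$ accounts for the layers which are unramified over $K$. When there are none, Iwasawa's formula and the surjectivity of the norm are the only restrictions on the class numbers. Taking $e_n=\max(0,\mu p^n+\lambda n+\nu)$, we obtain the following.

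\begin{corollary}\label{intro-triples}
Let $\lambda,\mu\geq 0$ and $\nu$ be integers. There is a $\Z_p$-extension of a number field with Iwasawa invariants $(\lambda,\mu,\nu)$ if and only if $(\lambda,\mu)\neq(0,0)$ or $\nu\geq0$.
\end{corollary}

The base field is part of the construction and has large degree. When $(\lambda,\mu)\ne(0,0)$, our extensions are not cyclotomic. The method does not apply to $p=2$, because it needs base fields with no primitive $p$-th root of unity.\\

We now outline the proof. For a finite set $T$ of tame primes we introduce a modified Iwasawa module $X_T$, in which ramification of index $p$ is allowed at $T$. We give a criterion for a submodule of finite index in $X_T$ to be the unramified Iwasawa module of its own fixed field. Put $\Omega=\Lambda/p\Lambda$. Over a suitable anticyclotomic extension of a CM field, we then choose $T$ so that
$$X_T\cong\Z_p^{\lambda}\oplus\F_p^{\lambda+2}\oplus\Omega^{\mu}.$$
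A part of $T$ is chosen so that its decomposition groups force the criterion to hold for a submodule of large index. Passing to this submodule removes the finite summand and postpones all growth of the class groups until a prescribed layer $m$. Finally, we fill in the layers below $m$ by adding a finite module, together with primes which start to ramify at different layers.

Several ingredients come from earlier work. The use of primes which split completely in an anticyclotomic tower to force $\mu>0$ is due to Iwasawa \cite{Iw73}. Alternating central embedding problems with base changes that preserve the unramified Galois group is the method of Ozaki \cite{Oz11}. It was simplified by Hajir--Maire--Ramakrishna \cite{HMR} and extended to splitting conditions by Maire--Sankara \cite{MS}. Those papers treat finite $p$-groups, whereas we need infinite groups with prescribed inertia subgroups.\\

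The construction controls the class groups themselves. Put $\omega_{n,m}=\omega_n/\omega_m$ for $n\geq m$ and $\omega_{n,m}=1$ for $n\leq m$. We call a decreasing sequence $(B_n)_{n\geq0}$ of submodules of a $\Lambda$-module $B$ an \emph{admissible filtration} if
$$\omega_0B\subseteq B_0\qquad\text{and}\qquad \omega_{n+1,n}B_n\subseteq B_{n+1}\quad\text{for all }n\ge0.$$
If some prime is totally ramified, the kernels of the maps $X\to A_n$ form such a filtration (Lemma \ref{descent}). Theorem \ref{intro-main} is deduced from the following result (Theorem \ref{modules}).

\begin{theorem}\label{intro-modules}
Let $\lambda,\mu,m\geq0$, and let $B$ be a finite $\Lambda$-module with an admissible filtration which is eventually zero. Then there is a $\Z_p$-extension with a totally ramified prime such that
$$A_n\cong(\Z_p/\omega_{n,m}\Z_p)^{\lambda}\oplus(\Omega/\omega_{n,m}\Omega)^{\mu}\oplus B/B_n\qquad\text{for all }n\geq0,$$
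as $\Lambda$-modules and compatibly with the norm maps. If $\lambda=\mu=0$, it can be taken to be the cyclotomic $\Z_p$-extension of a totally real field.
\end{theorem}

Here and below, $\Gamma$ acts trivially on $\Z_p$ and $\F_p$. The last assertion refines Ozaki's theorem on finite Iwasawa modules, since every filtration which is algebraically possible is realized along with the module.\\

In section 2 we collect two lemmas on the choice of auxiliary primes and recall how the groups $A_n$ are recovered from $X$. In section 3 we define $X_T$ and use it to make finite modifications of a $\Z_p$-extension. In section 4 we construct extensions with prescribed $\lambda$ and $\mu$ and postponed growth. In section 5 we combine these results.

\section{Arithmetic Preliminaries}

In this section we record the general facts on which the constructions rest. By a prime we always mean a finite prime. The infinite places impose no conditions, since $p$ is odd. We write $G_K$ for the absolute Galois group of $K$, $\Nm v$ for the norm of a prime $v$, $\kappa(v)$ for its residue field, and $\zeta_p$ for a primitive $p$-th root of unity. All homomorphisms are continuous, and generation of profinite groups is meant topologically.

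The first two lemmas share the following hypothesis.

\begin{assumption}\label{disjoint}
$K$ is a number field with $\zeta_p\notin K$, the extension $L/K$ is finite and Galois with $L\cap K(\zeta_p)=K$, and $g\in\Gal(L/K)$.
\end{assumption}

The condition on $L\cap K(\zeta_p)$ is automatic if $L/K$ is a $p$-extension. We say that a prime $q$ is \emph{of type $g$} if $\Nm q\equiv1\pmod p$, if $q$ is unramified in $L$, and if $g$ is the Frobenius of a prime above $q$. This prime is then used to define the local Galois group at $q$. The next lemma is a version with coefficients of the Gras--Munnier theorem \cite{GM}.

\begin{lemma}\label{one-prime}
Under Assumption \ref{disjoint}, let $W$ be an $\F_p[\Gal(L/K)]$-module generated by an element $w$ which is fixed by $g$. Let $S$ be a finite set of primes containing those above $p$ and those ramified in $L$, and let $\xi_v\in H^1(K_v,W)$ be given for $v\in S$. Then there are a prime $q\notin S$ of type $g$ and a class $\xi\in H^1(K,W)$ which is unramified outside $S\cup\{q\}$, restricts to $\xi_v$ at each $v\in S$, and maps the inertia group at $q$ onto $\F_pw$.
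\end{lemma}

\begin{proof}
Put $L'=L(\zeta_p)$ and $W^*=\Hom(W,\langle\zeta_p\rangle)$, and identify $\langle\zeta_p\rangle$ with $\F_p$ as a group. Let $\mathcal V$ be the finite group of classes in $H^1(K,W^*)$ which are unramified outside $S$. The normal subgroup $\Gal(L'/L)$ of $\Gal(L'/K)$ has order prime to $p$ and has no nonzero invariants in $W^*$. Hence $H^1(L'/K,W^*)=0$. So, for $0\ne y\in\mathcal V$, the set $y(G_{L'})$ is a nonzero Galois submodule of $W^*$, and it cannot annihilate the generator $w$. It follows that the map
$$G_{L'}\longrightarrow\Hom(\mathcal V,\F_p),\qquad h\longmapsto\big(y\mapsto y(h)(w)\big)$$
is surjective.

Let $\tilde g\in G_{K(\zeta_p)}$ be a lift of $g$. Since $\tilde g$ fixes $w$ and $\zeta_p$, the value $y(\tilde g)(w)$ depends only on the class of the cocycle $y$. After multiplying $\tilde g$ on the left by an element of $G_{L'}$, we may assume that
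$$y(\tilde g)(w)=-\sum_{v\in S}\langle\xi_v,y\rangle_v\qquad\text{for all }y\in\mathcal V,$$
where $\langle\ ,\ \rangle_v$ is the local Tate pairing. By Chebotarev's theorem, there is a prime $q\notin S$ whose Frobenius agrees with $\tilde g$ on the finite extension of $L'$ cut out by $\mathcal V$. It is of type $g$.

For $\chi\in H^1(K_q,\F_p)$ we have a class $\chi w\in H^1(K_q,W)$. The value $\langle\chi w,y\rangle_q$ is the pairing of $\chi$ with the unramified class $y(\cdot)(w)$. Hence, for a suitable ramified $\chi$, it equals $y(\tilde g)(w)$ for all $y\in\mathcal V$. Now, by Poitou--Tate duality \cite[(8.6.10)]{NSW}, the global classes unramified outside $S\cup\{q\}$ map onto the annihilator of $\mathcal V$ in
$$\bigoplus_{v\in S}H^1(K_v,W)\ \oplus\ H^1(K_q,W)/H^1_{\rm ur}(K_q,W).$$
The element $((\xi_v)_v,\chi w)$ lies in this annihilator, which proves the lemma.
\end{proof}

\begin{lemma}\label{kummer}
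Under Assumption \ref{disjoint}, let $V$ be a subspace of $\mathcal O_K^\times\otimes\F_p$ and let $V'\subset V$ be a hyperplane. There are infinitely many primes $q$ of type $g$ such that $V'$ is exactly the set of elements of $V$ which are $p$-th powers modulo $q$.
\end{lemma}

\begin{proof}
The group $\Gal(K(\zeta_p)/K)$ acts on $\Gal(K(\zeta_p,V^{1/p})/K(\zeta_p))$ through the cyclotomic character, and it acts trivially on $\Gal(L(\zeta_p)/K(\zeta_p))$. So these two extensions of $K(\zeta_p)$ are linearly disjoint. The lemma follows from Kummer theory and Chebotarev's theorem.
\end{proof}

Now let $K_\infty/K$ be a $\Z_p$-extension, and let $M$ be the maximal unramified abelian pro-$p$ extension of $K_\infty$. Then $X=\Gal(M/K_\infty)$, and we put $\cG=\Gal(M/K)$. The inertia groups in $\cG$ inject into $\Gamma$. Suppose that one of them maps onto $\Gamma$, and denote its element above $\gamma$ by $\gamma$ again. Then $\cG=X\rtimes\langle\gamma\rangle$, and each nontrivial inertia group has a unique generator of the form $x\gamma^{p^a}$ with $x\in X$ and $a\geq0$.

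\begin{lemma}\label{descent}
In this situation $A_n=X/Y_n$, where $Y_n$ is the submodule generated by $\omega_nX$ and by the elements $\omega_{n,a}x$, for $x\gamma^{p^a}$ running through the above generators. It suffices to use one inertia group from each conjugacy class. In particular, $(Y_n)_n$ is an admissible filtration of $X$.
\end{lemma}

\begin{proof}
By class field theory, $A_n$ is the quotient of $X\rtimes\langle\gamma^{p^n}\rangle$ by its commutator subgroup $\omega_nX$ and its inertia groups. The latter are generated by the elements $(\omega_{n,a}x)\gamma^{p^{\max(n,a)}}$, and one of these elements is $\gamma^{p^n}$. Conjugation in $\cG$ replaces $x$ by an arbitrary element of the form $\gamma^cx+\omega_ay$, with $c\in\Z_p$ and $y\in X$. Since $\omega_n$ divides $\omega_{n,a}\omega_a$, the description of $Y_n$ follows. It is admissible because $\omega_{n+1,a}$ is a multiple of $\omega_{n,a}$ and a divisor of $\omega_{n+1,n}\omega_{n,a}$.
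\end{proof}

\section{The modified Iwasawa module}

In this section $K_\infty/K$ is a $\Z_p$-extension with $\zeta_p\notin K$. We denote by $\Sigma$ the set of primes of $K$ which ramify in $K_\infty$, by $r$ the number of infinite places of $K$, and by $\fm$ the maximal ideal of $\Lambda$. We put
$$\delta(K_\infty/K):=r-|\Sigma|.$$
A prime $v$ is called \emph{tame} if $\Nm v\equiv1\pmod p$, and $T$ always denotes a finite set of tame primes.

\begin{definition}
Let $M_T$ be the maximal abelian pro-$p$ extension of $K_\infty$ which is unramified outside $T$ and has ramification index at most $p$ above $T$. We define
$$X_T:=\Gal(M_T/K_\infty),\qquad\cG_T:=\Gal(M_T/K),\qquad H_T:=\Hom(\cG_T,\F_p).$$
\end{definition}

Thus $X_\emptyset=X$ and $\cG_\emptyset=\cG$. For $v\in\Sigma$, let $\cD_v\cong\Z_p^2$ be the Galois group over $K_v$ of the compositum of $K_\infty K_v$ with the unramified $\Z_p$-extension of $K_v$. Its inertia subgroup $\cI_v\cong\Z_p$ is a direct factor. The decomposition groups above $v$ in $\cG_T$ are images of $\cD_v$. Moreover, $H_T$ is the group of characters $G_K\to\F_p$ which are unramified outside $\Sigma\cup T$ and which factor locally through $\cD_v$ at each $v\in\Sigma$. So $H_T$ is finite. Since $\cG_T\cong X_T\rtimes\Gamma$, we have
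\begin{equation}\label{generators}
\dim X_T/\fm X_T=\dim H_T-1.
\end{equation}
Using the local reciprocity maps at $\Sigma$, we also define
$$V_T:=\ker\Big(\mathcal O_K^\times\otimes\F_p\longrightarrow\bigoplus_{v\in\Sigma}\cI_v\otimes\F_p\ \oplus\ \bigoplus_{v\in T}\kappa(v)^\times\otimes\F_p\Big).$$
Observe that $\dim V_T\geq\delta(K_\infty/K)-|T|-1$.

\begin{lemma}\label{adding}
Let $q$ and $q'$ be distinct tame primes outside $T$.
\begin{enumerate}
\item We have $\dim H_{T\cup\{q\}}\leq\dim H_T+1$. If $V_{T\cup\{q\}}\neq V_T$, then $H_{T\cup\{q\}}=H_T$.
\item If some element of $H_{T\cup\{q,q'\}}$ is ramified at both $q$ and $q'$, then $V_{T\cup\{q\}}=V_{T\cup\{q'\}}$.
\item If $q$ is inert in $K_\infty$, then the kernel of $X_{T\cup\{q\}}\to X_T$ has order at most $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality in (1) holds because tame inertia is procyclic. Let $\chi\in H_{T\cup\{q,q'\}}$, viewed as an id\`ele class character. For $x\in V_T$, the reciprocity law gives $\chi_q(x)+\chi_{q'}(x)=0$. If $\chi$ is ramified at $q$, then the kernel of $\chi_q$ on $V_T$ is $V_{T\cup\{q\}}$. Otherwise $\chi_q$ vanishes on $V_T$. The same holds at $q'$, and this gives (1) and (2). The kernel in (3) is the inertia group of the unique prime of $K_\infty$ above $q$.
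\end{proof}

The following criterion allows us to pass from $X_T$ to an unramified Iwasawa module.

\begin{lemma}\label{criterion}
Let $X'\subseteq X_T$ be a submodule of finite index which contains none of the inertia groups above $T$, and let $K'_\infty$ be its fixed field. Assume the following.
\begin{enumerate}
\item[$(*)$] In every central extension of $\cG_T$ by $\F_p$ in which $X'$ and the decomposition groups above $T$ have abelian preimages, the preimage of $X_T$ is abelian.
\end{enumerate}
Then $M_T$ is the maximal unramified abelian pro-$p$ extension of $K'_\infty$.
\end{lemma}

\begin{proof}
Let $M'$ be that maximal extension. It is a Galois pro-$p$ extension of $K$. The inertia groups above $T$ have order $p$ and meet $X'$ trivially, so $M_T\subseteq M'$. Suppose that $M'\ne M_T$. Then $M'$ contains a field $\widetilde M\supset M_T$ whose Galois group over $K$ is a central extension of $\cG_T$ by $\F_p$. The preimage of $X'$ is abelian. A decomposition group above $T$ in $\Gal(\widetilde M/K)$ is a pro-$p$ extension of a procyclic group by a group of order $p$, so it is abelian. Its product with the central subgroup $\F_p$ is then abelian too. By $(*)$, the extension $\widetilde M/K_\infty$ is abelian. As $\widetilde M/M_T$ is unramified, this contradicts the maximality of $M_T$.
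\end{proof}

Our first application is a base change which removes the ramification at $T$ without changing the module.

\begin{proposition}\label{base-change}
For each finitely generated $\Lambda$-module $E$ there is a constant $c(E)>0$ with the following property. Suppose that $X_T\cong E$ and that $\delta(K_\infty/K)\geq|T|+c(E)$. Let a character $\psi_v:\cD_v\to\F_p$ be given for each $v\in\Sigma$. Then there is a character $\psi:G_K\to\F_p$ with these local components, whose fixed field $K'$ is not contained in $M_T$, such that $M_TK'$ is the maximal unramified abelian pro-$p$ extension of $K_\infty K'$.
\end{proposition}

\begin{proof}
Put $d=1+\dim E/\fm E$ and $e=|\Ext^1_\Lambda(E,\F_p)|$. We take $c(E)=d+e+1$.

Call a tame prime $q\notin T$ which is inert in $K_\infty$ \emph{essential} if $M_{T\cup\{q\}}\neq M_T$. By Lemma \ref{adding}(3), $X_{T\cup\{q\}}$ is then an extension of $X_T$ by $\F_p$. Suppose that two essential primes $q\neq q'$ give isomorphic extensions. Using lifts of one fixed element of $\cG_T$ above $\gamma$, we obtain an isomorphism $\cG_{T\cup\{q\}}\cong\cG_{T\cup\{q'\}}$ over $\cG_T$. The two resulting homomorphisms from $G_K$ to this central extension of $\cG_T$ differ by an element of $H_{T\cup\{q,q'\}}$ which is ramified at $q$ and $q'$. Hence $V_{T\cup\{q\}}=V_{T\cup\{q'\}}$. So at most $e$ hyperplanes of $V_T$ have the form $V_{T\cup\{q\}}$ with $q$ essential.

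Since $\dim V_T>e$, there are other hyperplanes. By Lemma \ref{kummer}, we can therefore find a tame prime $q\notin T$ with $M_{T\cup\{q\}}=M_T$, whose Frobenius is any prescribed element of the Frattini quotient of $\cG_T$ with nontrivial image in $\Gamma/\Gamma^p$. This quotient has a basis consisting of $d$ such elements, and our choice of $c(E)$ allows us to repeat the argument $d$ times. We obtain a set $T'=T\cup\{q_1,\dots,q_d\}$ such that $M_{T'}=M_T$ and the Frobenius elements of the $q_j$ generate $\cG_T$.

Now apply Lemma \ref{one-prime} with $W=\F_p$, $L=K_1$ and $g\neq1$. It gives a tame prime $q_0$ which is inert in $K_\infty$, and a character $\psi$ which equals $\psi_v$ at each $v\in\Sigma$ and whose ramified primes outside $\Sigma$ are exactly those of $T''=T'\cup\{q_0\}$. Its fixed field $K'$ lies in $M_{T''}$ and not in $M_T$. By Lemma \ref{adding}(3) we have $M_{T''}=M_TK'$, so
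$$\cG_{T''}=\cG_T\times\Delta,\qquad X_{T''}=X_T\times\Delta,\qquad\text{where }\Delta\cong\Gal(K'/K).$$

We apply Lemma \ref{criterion} to the submodule $X_T\times1$ of $X_{T''}$. It contains no inertia group above $T''$, because $\psi$ is ramified there. Consider a central extension as in $(*)$, and let $\tau$ be a lift to it of a generator of $\Delta$. Taking commutators with $\tau$ defines a character of $\cG_{T''}$. For $1\leq j\leq d$ the inertia group at $q_j$ is $\Delta$, so this character vanishes on the decomposition groups above $q_j$. These groups generate $\cG_{T''}$. Hence $\tau$ is central, and $(*)$ holds.
\end{proof}

\begin{remark}\label{iterate}
In Proposition \ref{base-change}, restriction identifies the group $\cG$ of $K_\infty K'/K'$ with $\cG_T$. Up to conjugacy, the decomposition and inertia groups of a prime of $K'$ above $v\in\Sigma$ become the images of $\ker\psi_v$ and $\cI_v\cap\ker\psi_v$. The base change multiplies $r$ by $p$ and $|\Sigma|$ by at most $p$, so it does not decrease $\delta$. Also $\zeta_p\notin K'$. Thus the proposition can be applied repeatedly.
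\end{remark}

Now we can add a finite module with a prescribed filtration.

\begin{proposition}\label{finite}
Suppose that some prime is totally ramified in $K_\infty/K$. Let $B$ be a finite $\Lambda$-module with an admissible filtration which is eventually zero. Assume that $\delta(K_\infty/K)$ exceeds a constant depending only on the isomorphism classes of $X$ and $B$. Then there is a field $K'$, obtained from $K$ by successive cyclic extensions of degree $p$ and linearly disjoint from $K_\infty$, with the following properties.
\begin{enumerate}
\item $K_\infty K'/K'$ has a totally ramified prime, and $\delta(K_\infty K'/K')\geq\delta(K_\infty/K)$.
\item Its Iwasawa module is $X\oplus B$, and the $p$-class group of its $n$-th layer is the quotient $A_n\oplus B/B_n$.
\item If $B_0=0$, then every prime of $\Sigma$ splits completely in $K'$.
\end{enumerate}
\end{proposition}

\begin{proof}
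Choose a composition series $B=B^0\supset B^1\supset\dots\supset B^s=0$. We assume that $\delta(K_\infty/K)>c(X\oplus B/B^i)$ for all $i$, which justifies every use of Proposition \ref{base-change} below. Write $\cG=X\rtimes\langle\gamma\rangle$ as in Lemma \ref{descent}.\\

First we create some ramified primes. Say that $v\in\Sigma$ has \emph{level} $n$ if one of its decomposition groups has image $\Gamma^{p^n}$ in $\Gamma$ and has inertia subgroup $\langle\gamma^{p^n}\rangle$. There is a prime of level $0$. Consider Proposition \ref{base-change} with $T=\emptyset$. A prime with $\psi_v=0$ is replaced by $p$ primes with the same local groups. If $v$ has level $n$ and $\psi_v$ is the projection to $\Gamma^{p^n}/\Gamma^{p^{n+1}}$, then $v$ is replaced by a prime of level $n+1$. So, after finitely many base changes, we may assume that there are distinct primes $v_{n,y}$ of level $n$, indexed by the pairs $(n,y)$ with $0\neq y\in B_n$, together with one more prime of level $0$. By Lemma \ref{descent}, the submodules $Y_n$ have not changed. If $B_0=0$, this step is not needed.\\

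Put $\widetilde\cG=(X\oplus B)\rtimes\langle\gamma\rangle$, which contains $\cG$. For each $v\in\Sigma$ fix a local homomorphism $\varphi_v:\cD_v\to\cG$, using the decomposition groups just described for the distinguished primes. We lift it to $\widetilde\varphi_v:\cD_v\to\widetilde\cG$ as follows. If $v=v_{n,y}$, then $\cD_v=\langle g\rangle\times\langle\sigma\rangle$, where $g$ generates $\cI_v$, $\varphi_v(g)=\gamma^{p^n}$ and $\varphi_v(\sigma)\in X$. We set
$$\widetilde\varphi_v(g)=y\gamma^{p^n},\qquad\widetilde\varphi_v(\sigma)=\varphi_v(\sigma).$$
These two elements commute. For all other $v$ we set $\widetilde\varphi_v=\varphi_v$.

By induction on $i$, we construct an extension $K^i$ of $K$ in which $\Sigma$ splits completely, together with an isomorphism, compatible with the maps to $\Gamma$, between the group $\cG$ of $K_\infty K^i/K^i$ and $\widetilde\cG/B^i$. We require the local homomorphism at each prime above $v\in\Sigma$ to be conjugate to $\widetilde\varphi_v$ modulo $B^i$. We start with $K^0=K$.

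Given $K^i$, consider the problem of lifting $G_{K^i}\to\widetilde\cG/B^i$ to the central extension $\widetilde\cG/B^{i+1}$. It is solvable locally above $\Sigma$ by conjugates of the $\widetilde\varphi_v$, and it has unramified local solutions elsewhere. The map $H^2(K^i,\F_p)\to\prod_vH^2(K^i_v,\F_p)$ is injective, as one sees by adjoining $\zeta_p$ and using the Brauer--Hasse--Noether theorem. So a global lift exists. Its inertia groups outside $\Sigma$ lie in $B^i/B^{i+1}$, which injects into a finite quotient, so it is finitely ramified. By Lemma \ref{one-prime}, we can twist it by a character so that it agrees with the chosen local solutions above $\Sigma$ and is ramified at exactly one further prime $q$, which is tame and inert in $K_\infty K^i$.

The twisted lift is surjective, because its inertia group at $q$ is $B^i/B^{i+1}$. It factors through the group $\cG_{\{q\}}$ of $K_\infty K^i/K^i$. By Lemma \ref{adding}(3), it identifies $\cG_{\{q\}}$ with $\widetilde\cG/B^{i+1}$. Now Proposition \ref{base-change}, with $T=\{q\}$ and all $\psi_v=0$, gives $K^{i+1}$.\\

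Take $K'=K^s$. By Lemma \ref{descent}, the $n$-th class group is the quotient of $X\oplus B$ by
$$Y_n\oplus\Big(\omega_nB+\sum_{a\geq0}\omega_{n,a}B_a\Big).$$
The second summand equals $B_n$, because the filtration is admissible.
\end{proof}

\section{On the invariants $\lambda$ and $\mu$}

In this section we construct $\Z_p$-extensions with given $\lambda$ and $\mu$ whose class groups are trivial up to a given layer. We begin with the base fields.\\

Let $k=\Q(\sqrt{1-p})$, with discriminant $D$ and quadratic character $\chi$. The prime $p$ splits in $k$, say $p=\mathfrak p\bar{\mathfrak p}$. The class number $h$ of $k$ is prime to $p$. Indeed, $h=1$ if $D\geq-4$. Otherwise Dirichlet's formula gives $h\leq\varphi(|D|)/2$, where $\varphi$ is Euler's function, and this is at most $p-1$ because $D$ divides $4(p-1)$.

Let $F$ be a totally real field in which $p$ is unramified, and put $K=Fk$. Note that $\zeta_p\notin K$ and $K\cap F(\zeta_p)=F$. An abelian pro-$p$ extension of $K$, or a character of one, is called \emph{anticyclotomic} if complex conjugation acts on it by $-1$. The anticyclotomic characters with values in $\F_p$ form the group $H^1(F,\F_p(\chi))$. Suppose that the minus part of the $p$-class group of $K$ is trivial. Then class field theory identifies the Galois group of the maximal anticyclotomic extension unramified outside $p$ with
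\begin{equation}\label{anticyclotomic}
\prod_{w\mid\mathfrak p}U_w,\qquad U_w\cong\Z_p^{[K_w:\Q_p]}.
\end{equation}
Here $U_w$ is the group of principal units of $K_w$, and it is the inertia group of both $w$ and $\bar w$.

\begin{proposition}\label{seed}
For every power $f$ of $p$ there is a totally real field $F$, unramified at $p$, with distinct primes $v_0,v_1,\dots,v_f$ above $p$, such that the following hold. Put $K=Fk$, and let $w_i$ be the prime of $K$ above $v_i$ and $\mathfrak p$.
\begin{enumerate}
\item The minus part of the $p$-class group of $K$ is trivial.
\item $F$ has no cyclic extension of degree $p$ which is unramified outside $\{v_0,\dots,v_f\}$.
\item The prime $v_0$ has degree $f$, and $v_1,\dots,v_f$ have degree one.
\item Let $\cA\cong U_{w_0}$ be the Galois group of the maximal anticyclotomic extension of $K$ unramified outside $v_0$. The Frobenius elements of $w_1,\dots,w_f$ form a $\Z_p$-basis of $\cA$.
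\end{enumerate}
\end{proposition}

\begin{proof}
We start with two observations. If $q$ is a tame prime of $F$ which is inert in $Fk$, then
\begin{equation}\label{inert}
H^1(F_q,\F_p(\chi))=0,
\end{equation}
since $H^0$ and $H^2$ vanish. Next, (1) passes from $F$ to any cyclic extension $F'$ of degree $p$ which is ramified only at such a prime $q$. Otherwise $F'k$ would have a nonzero unramified anticyclotomic character of order $p$ fixed by $\Gal(F'/F)$. By inflation--restriction, it would come from an anticyclotomic character of $Fk$. That character would be unramified outside $q$, and also at $q$ by \eqref{inert}, contrary to (1) for $F$.\\

Now we treat $f=1$. Let $k_1$ be the first layer of the anticyclotomic $\Z_p$-extension of $k$. It is dihedral over $\Q$ and ramified at $\mathfrak p$. It defines a non-split extension of $\Gal(k_1/\Q)$-modules
$$0\longrightarrow\F_p(\chi)\longrightarrow W\longrightarrow\F_p\longrightarrow0,$$
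whose class we denote by $\eta\in H^1(\Q,\F_p(\chi))$. Let $\Q_1$ be the first layer of the cyclotomic $\Z_p$-extension of $\Q$. We apply Lemma \ref{one-prime} over $\Q$ with $L=k_1\Q_1$. We take for $g$ an element which is a reflection on $k_1$ and is nontrivial on $\Q_1$, and for $w$ a nonzero vector fixed by $g$. At $p$ we prescribe the image of a nonzero unramified class in $H^1(\Q_p,\F_p(\chi))$. At the primes dividing $D$ we prescribe zero. We obtain a class $\xi$ and a tame prime $q$ which is inert in $k$ and in $\Q_1$.

The image of $\xi$ in $H^1(\Q,\F_p)$ cuts out a cyclic field $F$ of degree $p$ which is ramified only at $q$ and in which $p$ splits. Thus (1) holds. Over $F$, the class $\xi$ is the image of some $b\in H^1(F,\F_p(\chi))$. As a character of $G_K$, the class $b$ is unramified outside $pq$ because $\xi$ and $W$ are, and it is unramified at $q$ by \eqref{inert}. Fix a prime $v_1$ of $F$ above $p$. Locally at $v_1$, the class $b$ is the sum of a nonzero unramified character and a multiple of the ramified character $\eta$. So $b$ and $\eta$ are linearly independent at $v_1$. By \eqref{anticyclotomic}, both are linear combinations of characters $\eta_v$, indexed by the primes $v\mid p$ of $F$, with $\eta_v$ ramified only above $v$. Hence there is $v_0\neq v_1$ such that $\eta_{v_0}$ is locally nontrivial at $v_1$. This gives (3) and (4).

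For (2), let $\widetilde F$ be the maximal pro-$p$ extension of $F$ unramified outside $p$. The Frattini quotient of $\Gal(\widetilde F/\Q)$ is $\Gal(F\Q_1/\Q)$, in which $q$ does not split. So $q$ does not split in $\widetilde F$, and $\Gal(\widetilde F/F)$ is generated by one Frobenius element. Therefore $F\Q_1$ is the only cyclic extension of $F$ of degree $p$ inside $\widetilde F$. It is ramified at all the $p\geq3$ primes above $p$, so (2) holds.\\

Finally we pass from $f$ to $pf$. Apply Lemma \ref{one-prime} over $F$, with $W=\F_p$, $L=K$ and $g\neq1$. We obtain a cyclic extension $F'/F$ of degree $p$, ramified at exactly one tame prime $q$ which is inert in $K$, such that $v_0$ is inert and $v_1,\dots,v_f$ split. We equip $F'$ with the primes above $v_0,\dots,v_f$. Then (1) and (3) hold. Consider the maximal pro-$p$ extension of $F'$ unramified outside these primes. By (2) for $F$, its Galois group over $F$ is generated by an inertia group at $q$, which has order $p$. This proves (2) for $F'$.

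Put $\Delta=\Gal(F'/F)$. The restriction map $\cA'\to\cA$ is the norm map on the principal units of an unramified extension, so it induces an isomorphism $\cA'_\Delta\cong\cA$. By Nakayama's lemma, the $pf$ Frobenius elements generate $\cA'$ over $\Z_p[\Delta]$. They are permuted by $\Delta$ and $\cA'\cong\Z_p^{pf}$, so they form a basis.
\end{proof}

\begin{theorem}\label{delay}
Let $\lambda,\mu,m,R\geq0$ be integers. There is a $\Z_p$-extension $K'_\infty/K'$ with a totally ramified prime, with $\zeta_p\notin K'$ and $\delta(K'_\infty/K')\geq R$, whose Iwasawa module and $p$-class groups are
$$X'\cong\Z_p^\lambda\oplus\Omega^\mu,\qquad A_n'=X'/\omega_{n,m}X'\quad(n\geq0).$$
If $m=0$, then all the ramified primes are totally ramified.
\end{theorem}

\begin{proof}
Let $F$ and $K$ be as in Proposition \ref{seed}, with $f$ sufficiently large in terms of $\lambda,\mu,m$ and $R$. Note that $r=[F:\Q]>f$. Put $t=\lambda+2$ and $N=m+1$. A bar on a character denotes its reduction modulo $p$.\\

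\noindent\emph{Step 1: The $\Z_p$-extension of $K$.} For $1\leq i\leq\lambda$, let $\ell_i:G_K\to U_{w_i}\cong\Z_p$ be the projection given by \eqref{anticyclotomic}, and put $\rho=(\ell_1,\dots,\ell_\lambda)$. For a surjection $\ell_0:\cA\to\Z_p$, put
$$\ell=\ell_0+p^m(\ell_1+\dots+\ell_\lambda).$$
Let $K_\infty$ be the fixed field of $\ker\ell$, and normalize $\gamma$ by $\ell(\gamma)=1$. Then $\Sigma=\{w_i,\bar w_i:0\leq i\leq\lambda\}$. The primes $w_0$ and $\bar w_0$ are totally ramified, and the others have inertia group $\Gamma^{p^m}$.

For $1\leq i\leq\lambda$, the group $\cD_{w_i}$ is the Galois group of the maximal abelian pro-$p$ extension of $K_{w_i}=\Q_p$. Let $g_i$ be the inertia element with $\ell_i(g_i)=1$, let $\phi_i$ be a Frobenius lift, and put $\sigma_{w_i}=g_i^{\ell(\phi_i)}\phi_i^{-p^m}$. Then $\ell(\sigma_{w_i})=0$. The matrix $(\ell_j(\sigma_{w_i}))_{1\leq i,j\leq\lambda}$ is the sum of the diagonal matrix with entries $\ell_0(\phi_i)$ and a matrix which does not depend on $\ell_0$. Its determinant is a multilinear polynomial in the $\ell_0(\phi_i)$ which is nonzero modulo $p$. By Proposition \ref{seed}(4), and since $f>\lambda$, we can choose the surjection $\ell_0$ so that
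\begin{equation}\label{basis}
\rho(\sigma_{w_1}),\dots,\rho(\sigma_{w_\lambda})\text{ is a basis of }\Z_p^\lambda.
\end{equation}
In particular $\sigma_{w_i}$ is not a $p$-th power, so $\ell(\cD_{w_i})=\Z_p$. By complex conjugation the same holds at $\bar w_i$. Thus no prime of $\Sigma$ splits in $K_\infty$. For each $v\in\Sigma$, let $\sigma_v$ generate the kernel of $\ell$ on $\cD_v$, keeping the above choice at $w_1,\dots,w_\lambda$. Since $\cD_v$ is abelian, the image of $\sigma_v$ in any $X_T$ is fixed by $\Gamma$. We denote this image by $\sigma_v$ as well.

Complex conjugation acts on $H_\emptyset$. The plus part is zero by Proposition \ref{seed}(2), and by \eqref{anticyclotomic} the minus part has the basis $\bar\ell_0,\dots,\bar\ell_\lambda$. The map $\rho$ factors through $\cG$. By \eqref{generators} and \eqref{basis}, the $\Gamma$-invariant elements $\sigma_{w_1},\dots,\sigma_{w_\lambda}$ generate $X$. Therefore
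\begin{equation}\label{X-seed}
\rho:X\xrightarrow{\ \sim\ }\Z_p^\lambda.
\end{equation}
The class number of $K$ is prime to $p$, so $H_\emptyset$ is dual to the cokernel of the map defining $V_\emptyset$. Hence
$$\dim V_\emptyset=(r-1)-(2\lambda+2)+(\lambda+1)=r-t.$$

We will later change $\ell_0$ by an element of $p^N\Hom(\cA,\Z_p)$. Such a change preserves \eqref{basis}, and hence all of the above. It also preserves $K_N$, the groups $H_T$ and $V_T$, the quotients $\cD_v\otimes\F_p$ of the local Galois groups, and the lines spanned by the $\sigma_v$ in these quotients.\\

\noindent\emph{Step 2: The set $T$.} Put $\Sigma^\circ=\Sigma\setminus\{w_1,\dots,w_\lambda\}$, a set of $t$ primes. Consider the $\Gal(K_N/K)$-module
$$W=(\Omega/\omega_N\Omega)^\mu\oplus\F_p^{\Sigma^\circ}.$$
Call a set of tame primes \emph{adjustable} if their Frobenius elements satisfy $\ell(\Fr_v)\equiv0\pmod{p^N}$ and are linearly independent in $\cA/p\cA$.

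Let $L\supseteq K_N$ be the extension of $K$ with Galois group $(\cA\times\Z_p^\lambda)\otimes\Z/p^N\Z$, where the second factor is given by $\rho$. Fix $z\in\F_p^\lambda$. The elements $g\in\Gal(L/K_N)$ with $\bar\rho(g)=z$ have $p^{f-1}$ different images in $\cA/p\cA$. So, given an adjustable set with fewer than $f-1$ elements, we can choose such a $g$ for which the set remains adjustable on adding any prime of type $g$. The adjustable sets below have size bounded in terms of $\lambda,\mu$ and $m$, so this always applies.

Using Lemma \ref{kummer}, choose successively the primes of an adjustable set $T_1$, one for each triple
$$(x,y,z)\in(W\setminus\fm W)\times W\times\F_p^\lambda.$$
We require that the prime $v$ attached to $(x,y,z)$ satisfies $\bar\rho(\Fr_v)=z$, and that each new prime lowers the dimension of $V$ by one. Next, observe that $\mathcal O_K^\times\otimes\F_p=\mathcal O_F^\times\otimes\F_p$. Applying Lemma \ref{kummer} to $K/F$, choose a set $T_2$ of primes of $K$ lying above tame primes of $F$ which are inert in $K$, each lowering the dimension of $V$ by one, until $V_{T_1\cup T_2}=0$. Here we use that a quadratic extension of the residue field does not affect being a $p$-th power. By Lemma \ref{adding}(1),
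$$|T_1\cup T_2|=r-t,\qquad H_{T_1\cup T_2}=H_\emptyset.$$
The primes of $T_2$ are fixed by complex conjugation, so they split completely in every anticyclotomic extension in which they are unramified.

For $v\in T_1\cup T_2$, the group $G_{K_v}$ acts trivially on $W$. A class in $H^1(K_v,W)$ is then given by its values on a generator $\tau_v$ of tame inertia and on a Frobenius lift $\phi_v$, and these values are arbitrary. We prescribe local classes $\xi_v\in H^1(K_v,W)$ as follows.
\begin{itemize}
\item If $v\in T_1$ is attached to $(x,y,z)$, then $\xi_v(\tau_v)=x$ and $\xi_v(\phi_v)=y$.
\item If $v\in T_2$, then $\xi_v$ is any class with $\xi_v(\tau_v)\notin\fm W$.
\item If $v\in\Sigma^\circ$, then $\xi_v$ is a character of $\cD_v$, with values in the summand $\F_p$ indexed by $v$, such that $\xi_v(\sigma_v)\neq0$. If $v$ is totally ramified in $K_\infty$, then $\cD_v=\cI_v\times\langle\sigma_v\rangle$, and we take $\xi_v$ unramified.
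\item At all other primes above $p$, we take $\xi_v=0$.
\end{itemize}
Now apply Lemma \ref{one-prime} in turn to each of the $\mu+t$ cyclic summands of $W$, choosing $g\in\Gal(L/K_N)$ as above. We obtain a set $Q$ of $\mu+t$ new primes such that $T_1\cup Q$ is adjustable. We also obtain a class $\xi\in H^1(K,W)$ with the prescribed local components, which is unramified outside $\Sigma\cup T$, where $T=T_1\cup T_2\cup Q$. By construction and by Lemma \ref{adding}(1),
\begin{equation}\label{T-properties}
|T|=r+\mu,\qquad\dim H_T\leq1+\lambda+\mu+t,\qquad\xi(\tau_v)\notin\fm W\quad\text{for all }v\in T.
\end{equation}
The Frobenius elements of $T_1\cup Q$ are part of a basis of $\cA$. So we can change $\ell_0$ by an element of $p^N\Hom(\cA,\Z_p)$ in such a way that $\ell$ vanishes on all of them. We make this change. From now on, every prime of $T$ splits completely in $K_\infty$.\\

\noindent\emph{Step 3: The structure of $X_T$.} The restriction of $\xi$ to $G_{K_\infty}$ gives a $\Lambda$-homomorphism $\xi:X_T\to W$. Let $Z\subseteq X_T$ be the $\Z_p$-span of $\sigma_{w_1},\dots,\sigma_{w_\lambda}$, and let $J$ be the kernel of $\rho$ on $X_T$. Then $X_T=Z\oplus J$, with $Z\cong\Z_p^\lambda$ and $\xi(Z)=0$. By \eqref{X-seed}, $J$ is generated by the inertia groups above $T$, so $pJ=0$.

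Let $P$ be the span of the $J$-components of the $\sigma_v$ for $v\in\Sigma^\circ$. It is fixed by $\Gamma$, and $\xi$ maps it isomorphically onto $\F_p^{\Sigma^\circ}$. Hence $J=P\oplus J_0$, where $J_0$ is the kernel of $J\to W\to\F_p^{\Sigma^\circ}$. By \eqref{generators} and \eqref{T-properties}, the $\Omega$-module $J_0$ can be generated by $\mu$ elements.

On the other hand, $K_n$ has $(r+\mu)p^n$ primes above $T$, while $\mathcal O_{K_n}^\times\otimes\F_p$ has dimension $rp^n-1$. So the ray class group of $K_n$ modulo the product of these primes has $p$-rank at least $\mu p^n+1$. It follows that $\dim X_T/(p,\omega_n)X_T\geq\mu p^n$ for all $n$. Hence $J_0$ has $\Omega$-rank at least $\mu$, and we conclude that
$$X_T=Z\oplus P\oplus J_0,\qquad J_0\cong\Omega^\mu.$$
The group $\xi(J)$ contains $W\setminus\fm W$, by the conditions at $T_1$, so it equals $W$. Comparing orders, we see that $\xi$ induces an isomorphism $J/\omega_NJ\cong W$. Thus
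\begin{equation}\label{coordinates}
(\bar\rho,\xi):X_T/(pZ\oplus\omega_NJ)\xrightarrow{\ \sim\ }\F_p^\lambda\oplus W.
\end{equation}

\medskip
\noindent\emph{Step 4: Removing the ramification at $T$.} Put
$$X'=Z\oplus\omega_mJ=Z\oplus\omega_mJ_0\cong\Z_p^\lambda\oplus\Omega^\mu.$$
We check the hypotheses of Lemma \ref{criterion}. Since $\xi(X')\subseteq\fm W$, the submodule $X'$ contains no inertia group above $T$, by \eqref{T-properties}.

Consider a central extension as in $(*)$. Its commutator defines a $\Gamma$-invariant alternating pairing $\beta:X_T\times X_T\to\F_p$, which vanishes on $X'\times X'$. By invariance,
$$\beta(\omega_m^2J,X_T)=\beta(\omega_mJ,\omega_mX_T)=\beta(\omega_mJ,\omega_mJ)=0.$$
As $\omega_N\equiv\omega_m^p\pmod p$, the pairing descends through \eqref{coordinates} to $\F_p^\lambda\oplus W$. Let $v\in T_1$ be attached to $(x,y,z)$. Its decomposition group lies in $X_T$ and has abelian preimage. Therefore
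$$\beta\big((0,x),(z,y)\big)=\beta(\tau_v,\phi_v)=0.$$
Since the elements $x$ generate $W$, this shows that $\beta(J,X_T)=0$. We also have $\beta(Z,Z)=0$, because $Z\subseteq X'$. So $\beta=0$, which is $(*)$.

Let $\gamma\in\cG_T$ denote the generator of an inertia group above $w_0$ with $\ell(\gamma)=1$. Let $K'$ be the fixed field of $\cG'=X'\rtimes\langle\gamma\rangle$, and put $K'_\infty=K_\infty K'$. By Lemma \ref{criterion}, $M_T$ is the maximal unramified abelian pro-$p$ extension of $K'_\infty$. So the Iwasawa module of $K'_\infty/K'$ is $X'$, and $\langle\gamma\rangle$ is the inertia group of a totally ramified prime. The degree $[K':K]$ is a power of $p$, so $\zeta_p\notin K'$. Moreover, $\delta(K'_\infty/K')\geq[K':K](r-2\lambda-2)\geq R$.\\

\noindent\emph{Step 5: The class groups.} The class $\xi$ and the projection $W\to(\Omega/\omega_0\Omega)^\mu$ give a homomorphism $\theta:\cG_T\to\F_p^\mu$. It vanishes on the decomposition groups above $\Sigma$, and hence on $Z$, $P$ and $\gamma$. It induces an isomorphism $J_0/\omega_0J_0\cong\F_p^\mu$.

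A decomposition group above $v\in\Sigma$ is generated by $\sigma_v\in Z\oplus P$ and an element $x\gamma$ with $x\in X_T$. Since $\theta(x)=0$, the $J_0$-component of $x$ lies in $\omega_0J_0$, and it can be removed by conjugation. So some decomposition group above $v$ lies in $(Z\oplus P)\times\langle\gamma\rangle$. Consequently, the inertia groups above $v$ are the groups generated by the elements
$$(z_v+\pi_v+\omega_{a_v}j)\,\gamma^{p^{a_v}},\qquad j\in J_0,$$
for certain fixed $z_v\in Z$, $\pi_v\in P$ and $a_v\ge0$. Evaluating $\ell$, $\rho$ and the $\F_p^{\Sigma^\circ}$-component of $\xi$, we find the following.
\begin{itemize}
\item If $v\in\{w_0,\bar w_0\}$, then $a_v=0$ and $z_v=0$. For all other $v$ we have $a_v=m$.
\item The elements $z_{w_1},\dots,z_{w_\lambda}$ form a basis of $Z$.
\item We have $\pi_v=0$, unless $m>0$ and $v\in\{\bar w_1,\dots,\bar w_\lambda\}$.
\end{itemize}
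The nontrivial inertia groups of $\cG'$ are the intersections of these groups with $\cG'$. Each of them is generated by a $p^b$-th power of one of the above elements. So its generator is $x\gamma^{p^a}$, where
$$a=a_v+b,\qquad x=p^bz_v+\omega_aj,\qquad\omega_aj\in\omega_mJ_0.$$

Now let $Y_n\subseteq X'$ be as in Lemma \ref{descent}. If $z_v\neq0$, then $a=m+b$, and so $\omega_{n,a}p^bz_v\in\omega_{n,m}Z$. We also have
$$\omega_{n,a}\omega_aj\in\omega_nJ_0\cap\omega_mJ_0=\omega_{n,m}\omega_mJ_0.$$
Hence $Y_n\subseteq\omega_{n,m}X'$. Conversely, the elements $z_{w_i}\gamma^{p^m}$, for $1\le i\le\lambda$, generate inertia groups of $\cG'$. If $j$ belongs to an $\Omega$-basis of $J_0$, then the intersection of $\langle(\omega_0j)\gamma\rangle$ with $\cG'$ is generated by $(\omega_mj)\gamma^{p^m}$. The elements $z_{w_i}$ and $\omega_mj$ generate $X'$, so $Y_n=\omega_{n,m}X'$.

Finally, if $m=0$, then every inertia group above $\Sigma$ lies in $\cG'$ and maps onto $\Gamma$. This proves the last assertion.
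\end{proof}

\section{Class number sequences}

In this section we combine the constructions of sections 3 and 4. We first prove the statement on Galois modules.

\begin{theorem}\label{modules}
Let $\lambda,\mu,m,R\geq0$, and let $B$ be a finite $\Lambda$-module with an admissible filtration which is eventually zero. There is a $\Z_p$-extension $K_\infty/K$ with a totally ramified prime, with $\zeta_p\notin K$ and $\delta(K_\infty/K)\geq R$, such that $X\cong\Z_p^\lambda\oplus\Omega^\mu\oplus B$ and, compatibly with this isomorphism,
$$A_n\cong(\Z_p/\omega_{n,m}\Z_p)^{\lambda}\oplus(\Omega/\omega_{n,m}\Omega)^{\mu}\oplus B/B_n\qquad\text{for all }n\geq0.$$
If $\lambda=\mu=0$, we can take $K$ totally real and $K_\infty$ cyclotomic. If $m=0$ and $B_0=0$, we can take all the ramified primes to be totally ramified.
\end{theorem}

\begin{proof}
Apply Proposition \ref{finite} to an extension given by Theorem \ref{delay}. This is possible because the constant in that proposition depends only on $\Z_p^\lambda\oplus\Omega^\mu$ and $B$, while $\delta$ can be made arbitrarily large.

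If $\lambda=\mu=0$, we may start instead from $\Q_\infty/\Q_j$, where $\Q_j$ is a high layer of the cyclotomic $\Z_p$-extension of $\Q$. This extension has $X=0$, a single ramified prime, which is totally ramified, and $\delta=p^j-1$. Cyclic extensions of odd degree of totally real fields are totally real, so the resulting field is totally real.
\end{proof}

Observe that the order of the group above is given by
\begin{equation}\label{orders}
\log_p|A_n|=\lambda\max(n-m,0)+\mu\max(p^n-p^m,0)+\log_p|B/B_n|.
\end{equation}
We can now prove the main result.

\begin{theorem}\label{main}
A sequence $(e_n)_{n\ge0}$ of non-negative integers is the class number sequence of a $\Z_p$-extension of a number field if and only if it satisfies conditions {\rm (a)} and {\rm (b)} of Theorem \ref{intro-main}. It comes from an extension with a totally ramified prime if and only if it is non-decreasing and satisfies {\rm (a)}.
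\end{theorem}

\begin{proof}
Let $K_\infty/K$ be any $\Z_p$-extension. Condition (a) is Theorem \ref{iwasawa}. Let $K_u$ be the largest layer which is unramified over $K$. Some prime is totally ramified in $K_\infty/K_u$, so the norm maps $A_{n+1}\to A_n$ are surjective for $n\geq u$. For $n\leq u$, the Hilbert $p$-class field of $K_n$ is the largest subfield of the Hilbert $p$-class field of $K_u$ which is abelian over $K_n$. Since $K_u/K_n$ is cyclic, the Galois group of this subfield over $K_u$ is $A_u/\omega_nA_u$. Therefore
\begin{equation}\label{unramified}
\log_p|A_n|=u-n+\log_p|A_u/\omega_nA_u|\qquad(0\leq n\leq u).
\end{equation}
This proves (b), with $C=A_u$. If some prime is totally ramified, then $u=0$ and the sequence is non-decreasing.\\

Conversely, assume (a) and (b). If the sequence is non-decreasing, we take $u=0$ and $C=\F_p^{e_0}$. In any case we may replace $C$ by $C/\omega_uC$, so that $\omega_uC=0$ and $|C|=p^{e_u}$. Choose $m\geq u$ such that the formula in (a) holds for all $n\geq m$. Let $E=\F_p^{e_m-e_u}$, and choose a decreasing sequence of subspaces $E_n$ with
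$$E_n=E\quad(n\leq u),\qquad\dim E/E_n=e_n-e_u\quad(u\leq n\leq m),\qquad E_n=0\quad(n\geq m).$$
Each $\omega_{n+1,n}$ acts on $E$ as $p=0$. So $B_n=\omega_nC\oplus E_n$ is an admissible filtration of $B=C\oplus E$, and it is eventually zero. Take the extension given by Theorem \ref{modules}, with $R=c(\Z_p^\lambda\oplus\Omega^\mu\oplus B)$. It has $A_u\cong C$, and by \eqref{orders} we have $|A_n|=p^{e_n}$ for all $n\geq u$. If $u=0$, we are done.

If $u>0$, apply Proposition \ref{base-change} $u$ times with $T=\emptyset$. Each time, take $\psi_v$ ramified if the inertia group of $v$ in $\Gamma$ is not contained in $\Gamma^{p^u}$, and take $\psi_v=0$ otherwise. By Remark \ref{iterate}, the group $\cG$ does not change, and each inertia group is replaced by its intersection with the preimage of $\Gamma^{p^u}$. So the $\Lambda$-modules $A_n$ with $n\geq u$ do not change, and now $K_u$ is the largest layer which is unramified over $K$. By \eqref{unramified}, we also have $|A_n|=p^{e_n}$ for $n\leq u$.
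\end{proof}

\begin{corollary}\label{triples}
Let $\lambda,\mu\geq0$ and $\nu$ be integers. They are the Iwasawa invariants of a $\Z_p$-extension of a number field if and only if $(\lambda,\mu)\neq(0,0)$ or $\nu\geq0$. If $\nu\geq-\mu$, the extension can be chosen so that all the ramified primes are totally ramified and Iwasawa's formula holds for every $n\geq0$.
\end{corollary}

\begin{proof}
The condition is necessary because $e_n\geq0$. If it holds, apply Theorem \ref{main} to the non-decreasing sequence $\max(0,\mu p^n+\lambda n+\nu)$. For the last assertion, apply Theorem \ref{modules} with $m=0$, $B=\F_p^{\mu+\nu}$ and $B_0=0$, and use \eqref{orders}.
\end{proof}

Our last consequence contrasts with Fukuda's theorem. If only one prime is known to be totally ramified, then the class groups of finitely many layers impose no restriction on $\lambda$ and $\mu$.

\begin{corollary}
Let $K_\infty/K$ be a $\Z_p$-extension with a totally ramified prime, and let $\lambda,\mu,m\geq0$ be arbitrary. There is a $\Z_p$-extension with a totally ramified prime and with invariants $\lambda$ and $\mu$, whose system of $p$-class groups and norm maps up to the $m$-th layer is isomorphic to $A_0\leftarrow A_1\leftarrow\dots\leftarrow A_m$ as a system of $\Lambda$-modules.
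\end{corollary}

\begin{proof}
Put $B=A_m$. Let $B_n$ be the kernel of the norm map $A_m\to A_n$ for $n\leq m$, and let $B_n=0$ for $n\geq m$. This filtration is admissible by Lemma \ref{descent}, so Theorem \ref{modules} applies.
\end{proof}

\end{document}
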